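\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\bE}{\mathbf{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Derandomized concentration bounds against an adversary, and edge coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kahn (2000) showed that the list chromatic index of a multigraph is asymptotic to its fractional chromatic index $\chi'_f$. When an adversary reveals the lists one color at a time, the best general bound has been $3\Delta/2$, where $\Delta$ is the maximum degree.

We show that $\chi'_f+O(\Delta^{3/4}\log^{1/4}\Delta)$ colors per edge suffice in this online setting. We also prove the conjecture of Beveridge, Bohman, Frieze \& Pikhurko (2008) that every graph has game chromatic index at most $(2-c)\Delta$, for an absolute constant $c>0$. Both proofs use a potential function, as in Harris (2018), with Shearer's polynomial in place of a union bound.

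Finally, we construct hypergraphs of bounded rank and arbitrarily large degree whose chromatic index exceeds $\chi'_f$ by a constant factor. This disproves Kahn's conjecture that his theorem extends to every fixed rank.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite loopless multigraph of maximum degree $\Delta$. Its \emph{chromatic index} $\chi'$ is the least number of matchings that cover $E$. Its \emph{fractional chromatic index} $\chi'_f$ is the least $q$ such that some random matching contains each edge with probability $1/q$. Its \emph{list chromatic index} $\chi'_\ell$ is the least $k$ such that the edges can be properly colored from any lists of size $k$. We have $\Delta\le\chi'_f\le\chi'\le\chi'_\ell$. The same definitions apply to hypergraphs.

The List Edge Coloring Conjecture asserts that $\chi'_\ell=\chi'$ for multigraphs, and Galvin \cite{galvin} proved the bipartite case. In \cite{kahn-list}, Kahn showed that $\chi'_\ell=(1+o(1))\Delta$ for simple graphs, and for hypergraphs of bounded rank and small codegree. Molloy \& Reed \cite{mr} reduced the error for simple graphs to $O(\sqrt\Delta\log^4\Delta)$. In \cite{kahn-multi,kahn-multilist}, Kahn used hard-core distributions on matchings to show that $\chi'_\ell=(1+o(1))\chi'_f$ for multigraphs. He conjectured that this holds for hypergraphs of every fixed rank. The survey \cite{survey} lists the conjecture as open even with $\chi'$ in place of $\chi'_\ell$, and we know of no later resolution.

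These asymptotic results use the Lov\'asz Local Lemma to avoid any dependence on $|V|$. Its usual form does not apply when an adversary reacts to the random choices. We consider two such settings.

\textbf{Online lists.} The \emph{painting game} is due to Schauz \cite{schauz} and Zhu \cite{zhu}. Each edge starts with $k$ tokens. In each round, Lister presents a nonempty set of uncolored edges, each of which loses a token, and Painter colors a matching inside that set. Painter loses if an uncolored edge has no tokens at the end of a round. The \emph{paint index} $\chi'_P$ is the least $k$ for which Painter can color every edge. Lister can present fixed lists one color at a time, so $\chi'_\ell\le\chi'_P$. In \cite{schauz}, Schauz extended the kernel arguments of \cite{galvin,bkw} to obtain $\chi'_P\le 3\Delta/2$. We are not aware of a better leading constant, even for simple graphs.

\textbf{The edge-coloring game.} Here Alice and Bob alternately color edges of a simple graph with $k$ colors, keeping the coloring proper. Alice wins if every edge gets colored. The \emph{game chromatic index} $\chi'_g$ is the least $k$ for which she can win, and trivially $\chi'_g\le 2\Delta-1$. In \cite{bbfp}, Beveridge et al.\ found graphs with $\chi'_g\ge1.008\Delta$. They conjectured that $\chi'_g\le(2-c)\Delta$ for an absolute constant $c>0$, and proved such a bound when $\Delta\ge(\frac12+\Omega(1))|V|$. Keusch \cite{keusch} weakened the hypothesis to $\Delta\ge C\log|V|$, where the logarithm comes from a union bound.

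\subsection{Our contributions}

In Section~\ref{paint-sec}, we determine the paint index asymptotically.

\begin{theorem}\label{paint-thm}
Every multigraph with $\Delta\ge2$ has $\chi'_P\le\chi'_f+O(\Delta^{3/4}\log^{1/4}\Delta)$.
\end{theorem}

This implies Kahn's theorem for multigraphs. To our knowledge, a polynomial saving in the error term is new for multigraphs even with fixed lists. For simple graphs with fixed lists, the bound of \cite{mr} remains stronger.

In Section~\ref{game-sec}, we prove the conjecture of Beveridge et al.

\begin{theorem}\label{game-thm}
For sufficiently large $\Delta$, Alice wins on every simple graph of maximum degree $\Delta$ with any $k\ge1.99\Delta$ colors, whoever starts. Consequently, there is a constant $c>0$ such that every simple graph has $\chi'_g\le(2-c)\Delta$.
\end{theorem}

Both proofs use a potential function, as Harris \cite{harris} did to derandomize concentration bounds for polynomials. He splits each random choice into small steps and assigns a potential summand to each statistic. Our proof of Theorem~\ref{paint-thm} resembles his in two further ways. First, an intractable conditional moment is replaced by a first-order estimate, with a fixed allowance for the remaining terms. Harris does this to make the estimate computable; in Section~\ref{paint-sec}, we do it to make the estimate \emph{local}. Second, the summands are controlled together, so the analysis of each may assume that all the others are below $1$.

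Harris keeps the sum of all summands below $1$, which would cost us a dependence on $\log|V|$. In Section~\ref{pot-sec}, we instead keep Shearer's polynomial \cite{shearer} of the summands positive. Harvey, Srivastava \& Vondr\'ak \cite{hsv} used this polynomial to round the variables of a Local Lemma instance one at a time. We observe that their argument needs neither a product space nor a predetermined sequence of steps.

Pegden \cite{pegden} obtained winning strategies from a different extension of the Local Lemma. Martingale methods also appear in the edge-arrival model of online edge coloring \cite{bsvw}, where the graph is unknown and $\Delta$ must grow with $|V|$.

In Section~\ref{hyper-sec}, we show that Theorem~\ref{paint-thm} has no analogue for general fixed rank, even without lists or an adversary. This disproves Kahn's conjecture. The construction does not use the potential method.

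\begin{theorem}\label{hyper-thm}
There are constants $r$ and $\eta>0$, and $r$-uniform hypergraphs with arbitrarily large $\chi'_f$, such that $\chi'\ge(1+\eta)\chi'_f$.
\end{theorem}

\subsection{Notation}

Logarithms are natural, and $[N]=\{1,\dots,N\}$. We write $1_M$ for the indicator vector of $M$, and $z(F)=\sum_{e\in F}z_e$. For $U\subseteq V$, we let $E(U)$ be the set of edges inside $U$.

The \emph{matching polytope} $\mathcal P$ is the convex hull of the indicator vectors of the matchings of $G$. We use the theorem of Edmonds \cite{edmonds}: a vector $z\ge0$ lies in $\mathcal P$ if and only if the edges at each vertex have total weight at most $1$, and $z(E(U))\le(|U|-1)/2$ whenever $|U|$ is odd.

\section{Derandomizing against an adversary}\label{pot-sec}

Fix an integer $R\ge1$, and assume $\Delta\ge2$. Let $\Gamma$ be the graph on $V$ that joins distinct vertices at distance at most $2R$ in $G$. Each closed neighborhood $\Gamma[v]$ has at most $D=\Delta^{2R+1}$ vertices.

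\begin{definition}[Safe vector]
For $\Phi\in\mathbb R_{\ge0}^V$ and $U\subseteq V$, let
$$
Z_U(\Phi)=\sum_{\substack{I\subseteq U\\ I\text{ independent in }\Gamma}}\ \prod_{v\in I}(-\Phi_v).
$$
We say that $\Phi$ is \emph{safe} if $Z_U(\Phi)>0$ for every $U\subseteq V$.
\end{definition}

For $v\in U$, we have the recurrence
\begin{equation}\label{rec}
Z_U=Z_{U-v}-\Phi_vZ_{U\setminus\Gamma[v]}.
\end{equation}
In the next proposition, (P3) adapts the rounding step of \cite{hsv}. The other properties are standard.

\begin{proposition}\label{safe-prop}
The following hold for non-negative vectors.
\begin{enumerate}
\item[(P1)] If every entry of $\Phi$ is at most $\frac14\Delta^{-2R-1}$, then $\Phi$ is safe.
\item[(P2)] Every entry of a safe vector is less than $1$.
\item[(P3)] Let $\Phi$ be safe, and let $K$ be a ball of radius $R$ in $G$. Let $\Phi'$ be a random vector with finitely many outcomes, which agrees with $\Phi$ outside $K$ and has $\bE[\Phi']\le\Phi$. Then some outcome of $\Phi'$ is safe.
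\item[(P4)] If $\Phi$ is safe and $\Phi'\le\Phi$, then $\Phi'$ is safe.
\end{enumerate}
\end{proposition}
\begin{proof}
For (P1), we show by induction on $|U|$ that $Z_U\ge(1-\frac1{2D})Z_{U-v}>0$ for all $v\in U$. Removing the neighbors of $v$ one at a time, the induction hypothesis gives
$$
Z_{U-v}\ge\bigl(1-\tfrac1{2D}\bigr)^DZ_{U\setminus\Gamma[v]}\ge\tfrac12Z_{U\setminus\Gamma[v]}.
$$
The claim now follows from (\ref{rec}) and $\Phi_v\le\frac1{4D}$. For (P2), note that $Z_{\{v\}}=1-\Phi_v$.

For (P3), the set $K$ is a clique of $\Gamma$. Hence every vector $\Phi''$ that agrees with $\Phi$ outside $K$ satisfies
$$
Z_V(\Phi'')=Z_{V\setminus K}(\Phi)-\sum_{v\in K}\Phi''_v\,Z_{V\setminus\Gamma[v]}(\Phi).
$$
This is affine and decreasing in the entries indexed by $K$. So some outcome $\Phi'$ has $Z_V(\Phi')\ge Z_V(\Phi)>0$, and $Z_V$ is positive on the segment from $\Phi$ to this outcome. Suppose the segment contains an unsafe point, and take the first one. By continuity, every $Z_U$ is non-negative there, and some $Z_U$ is zero. Repeated use of (\ref{rec}) then gives $Z_V\le Z_U=0$, a contradiction.

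For (P4), lower one entry at a time and apply (P3).
\end{proof}

Thus a player may use (P3) to select the outcome of each local random choice. The adversary may determine where the next choice occurs and what its distribution is. The number of choices is irrelevant.

\section{The painting game}\label{paint-sec}

\subsection{Overview}

We give each edge $e$ a clock $t_e$, which counts down when $e$ is presented. Suppose Painter colors a presented edge with probability $1/t_e$. Give the edge weight $1/t_e$ while it is uncolored, and weight $0$ afterward. This weight is a martingale, since $(1-\frac1t)\frac1{t-1}=\frac1t$.

The weights start inside $\mathcal P$ with some slack. While they stay inside, a random matching with the required marginals exists. We use one potential summand for each small constraint of $\mathcal P$ to keep them there. The difficulty is that a random matching is a global object, whereas (P3) handles only local choices. We therefore build each matching through short swaps.

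\subsection{Parameters and strategy}

We may assume that $\Delta$ is large, since coloring maximal matchings shows that $\chi'_P\le2\Delta-1$. Let $q=\chi'_f$, so that $\Delta\le q\le2\Delta$, and set
$$
L=\Bigl\lfloor\Bigl(\frac{\Delta}{21\log\Delta}\Bigr)^{1/4}\Bigr\rfloor\ge20,\qquad \epsilon=\frac1L,\qquad T=\lceil(1+5\epsilon)q\rceil,\qquad \tau=\lceil\epsilon q\rceil,\qquad R=9L.
$$

Each edge starts out \emph{active}, with $t_e=T$. An edge colored while active becomes \emph{done}. An edge whose clock reaches $\tau$ becomes \emph{expired}, and it keeps this status even after it is colored. Painter answers a presented set $H$ as follows.

\begin{algorithm}[H]
\caption{PAINT($H$)}
\begin{algorithmic}[1]
\State Let $M_0$ be a maximal matching among the expired edges of $H$.
\State Let $H'$ be the set of active edges of $H$ that meet no edge of $M_0$.
\State Choose a matching $M\subseteq H'$ by Proposition~\ref{round-prop}.
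\State Color $M_0\cup M$, and decrease $t_e$ by $1$ for each $e\in H'\setminus M$.
\end{algorithmic}
\end{algorithm}

A \emph{constraint} is an edge set $F$, together with a capacity $m_F$ and an anchor vertex, of one of two types:
\begin{enumerate}
\item $F$ is the set of edges at a vertex $v$. Here $m_F=1$ and the anchor is $v$.
\item $F=E(U)$, where $G[U]$ is connected and $|U|$ is odd with $3\le|U|\le L$. Here $m_F=(|U|-1)/2$ and the anchor is an arbitrary vertex of $U$.
\end{enumerate}
A matching contains at most $m_F$ edges of $F$, and so $|F|\le m_Fq$.

\begin{proposition}\label{small-prop}
If $y\ge0$ and $y(F)\le m_F$ for every constraint $F$, then $(1-\epsilon)y\in\mathcal P$.
\end{proposition}
\begin{proof}
The vertex constraints give $y(E(U))\le|U|/2$ for every $U$. If $|U|>L$, then $(1-\epsilon)|U|/2\le(|U|-1)/2$. So $(1-\epsilon)y$ satisfies the inequality of Edmonds for every connected odd set. Any odd set has an odd component, and its inequality follows by summing over components.
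\end{proof}

\subsection{Rounding a fractional matching locally}

The next proof uses the swap rounding of Chekuri, Vondr\'ak \& Zenklusen \cite{cvz}, who merge two matchings after cutting their alternating paths into short pieces.

\begin{proposition}\label{swap-prop}
For each $v\in V$, let $\hat\Phi_v:\mathbb R^E\to\mathbb R$ be affine, non-increasing in each coordinate, and non-negative on $\mathcal P$. Suppose $\hat\Phi_v$ depends only on edges whose endpoints are within distance $L$ of $v$. If $x\in\mathcal P$ and $\hat\Phi((1-\epsilon)x)$ is safe, then $\hat\Phi(1_M)$ is safe for some matching $M$ in the support of $x$.
\end{proposition}
\begin{proof}
Write $x=\sum_{i=1}^N\alpha_i1_{M_i}$ as a convex combination with positive coefficients, and let $\beta_i=\alpha_1+\dots+\alpha_i$. For $i=0,\dots,N$, we find a matching $J_i\subseteq M_1\cup\dots\cup M_i$ such that $\hat\Phi(z^{(i)})$ is safe, where
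$$
z^{(i)}=\beta_i1_{J_i}+(1-\epsilon)\sum_{j>i}\alpha_j1_{M_j}.
$$
We start with $J_0=\emptyset$, and finish by taking $M=J_N$. We pass from $z^{(i-1)}$ to $z^{(i)}$ in two stages. Write $J=J_{i-1}$.

\emph{Cutting.} The components of $J\triangle M_i$ are alternating paths and cycles. In each component with at least $L$ edges of $M_i$, divide these edges into consecutive blocks of between $L$ and $2L-1$ edges. For each edge of $M_i$ in no block, raise the contribution of $M_i$ from $(1-\epsilon)\alpha_i$ to $\alpha_i$. This preserves safety by (P4).

Next, process the blocks one at a time. In each block, discard a uniformly random edge from $M_i$, setting its contribution to $0$, and raise the other contributions to $\alpha_i$. Each expected contribution is at least $(1-\epsilon)\alpha_i$. Let $M'$ be what remains of $M_i$. Every component of $J\triangle M'$ has at most $4L-4$ edges of $M'$, and hence at most $8L$ edges in all.

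\emph{Merging.} We now have the terms $\beta_{i-1}1_J+\alpha_i1_{M'}$. Process the components of $J\triangle M'$ one at a time. With probability $\beta_{i-1}/\beta_i$, change $M'$ to agree with $J$ on the component. Otherwise, change $J$ to agree with $M'$ there. Both sets remain matchings, and the expected vector is unchanged. At the end the two sets coincide, and we call this matching $J_i$.

Every possible intermediate vector is non-negative and dominated by a convex combination of matchings, so it lies in $\mathcal P$. No random step increases any $\hat\Phi_v$ in expectation. Each random step changes only edges of a connected subgraph with at most $8L$ edges, so it changes $\hat\Phi$ only within a ball of radius $9L=R$. By (P3), each step has a safe outcome, and we select it.
\end{proof}

\subsection{The potential function}

For a constraint $F$, let $\ell(F)$ be the sum of $1/t_e$ over its active and expired edges. We define the summand
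$$
\Psi_F=\exp\Bigl(a_F\bigl(\ell(F)-(1-3\epsilon)m_F\bigr)\Bigr),\qquad\text{where }a_F=\frac{\epsilon\tau}{m_F}.
$$
Let $\Phi_v$ be the sum of $\Psi_F$ over the constraints anchored at $v$. If $\Phi$ is safe, then (P2) gives
\begin{equation}\label{load}
\ell(F)<(1-3\epsilon)m_F\le(1-\epsilon)^3m_F\qquad\text{for every constraint }F.
\end{equation}

\begin{proposition}\label{init-prop}
The initial vector $\Phi$ is safe.
\end{proposition}
\begin{proof}
Initially $\ell(F)\le m_Fq/T\le(1-4\epsilon)m_F$, since $\epsilon\le1/20$. Hence $\Psi_F\le e^{-\epsilon^2\tau}\le e^{-\Delta/L^3}\le\Delta^{-21L}$.

A connected set of at most $L$ vertices containing $v$ is the vertex set of a walk from $v$ of length at most $2L$. So at most $\Delta^{2L+1}$ constraints are anchored at $v$. Therefore $\Phi_v\le\Delta^{-19L+1}\le\frac14\Delta^{-2R-1}$, and (P1) applies.
\end{proof}

\begin{proposition}\label{round-prop}
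If $\Phi$ is safe at the start of a round, then some matching $M\subseteq H'$ leaves it safe at the end.
\end{proposition}
\begin{proof}
For each constraint $F$, define
$$
P_F=a_F\sum_{e\in F\cap H'}\frac1{t_e(t_e-1)},\qquad Q_F(z)=a_F\sum_{e\in F\cap H'}\frac{z_e}{t_e-1}.
$$
If Painter chooses $M$, then $\Psi_F$ is multiplied by $e^{P_F-Q_F(1_M)}$. We replace this nonlinear expression by the first-order estimate
$$
\hat\Psi_F(z)=\Psi_F\,e^{P_F}\bigl(1-(1-\epsilon)Q_F(z)\bigr).
$$
Let $\hat\Phi_v$ be the sum of $\hat\Psi_F$ over the constraints anchored at $v$.

Active edges have $t_e-1\ge\tau$. So for $z\in\mathcal P$ we have $0\le Q_F(z)\le a_Fm_F/\tau=\epsilon$. In particular, $\hat\Phi$ has the form required by Proposition~\ref{swap-prop}. Also, $e^{-Q}\le1-(1-\epsilon)Q$ for $0\le Q\le\epsilon$. So the new value of $\Phi$ is at most $\hat\Phi(1_M)$.

Set $x_e=(1-\epsilon)^{-2}/t_e$ for $e\in H'$, and $x_e=0$ otherwise. By (\ref{load}) and Proposition~\ref{small-prop}, we have $x\in\mathcal P$. Moreover, $(1-\epsilon)Q_F((1-\epsilon)x)=P_F$, and so
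$$
\hat\Psi_F((1-\epsilon)x)=\Psi_F\,e^{P_F}(1-P_F)\le\Psi_F.
$$
Thus $\hat\Phi((1-\epsilon)x)$ is safe by (P4). Proposition~\ref{swap-prop} gives a matching $M\subseteq H'$ with $\hat\Phi(1_M)$ safe. A second use of (P4) completes the proof.
\end{proof}

\subsection{Finishing the induction}

\begin{proof}[Proof of Theorem~\ref{paint-thm}]
By Propositions~\ref{init-prop} and \ref{round-prop}, inequality (\ref{load}) holds after every round. An expired edge permanently contributes $1/\tau$ at each endpoint. So at most $\tau$ edges at any vertex ever expire.

Suppose an edge $e$ is presented but not colored. Then either its clock decreases, or it meets an edge of $M_0$. The first case occurs at most $T-\tau$ times. The second occurs at most $2\tau$ times, because each expired edge is colored only once. Therefore
\[
\chi'_P\le T+\tau+1\le(1+6\epsilon)q+3=\chi'_f+O(\Delta^{3/4}\log^{1/4}\Delta).\qedhere
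\]
\end{proof}

\section{The edge-coloring game}\label{game-sec}

\subsection{Strategy overview}

We follow the plan of Keusch \cite{keusch}. Alice first uses random colors, so that most pairs of adjacent vertices share many colors. She then colors the few exceptional edges before they can be blocked. We arrange this plan so that every random choice is local.

Let $G$ be simple and $\Delta$ large. We may assume $1.99\Delta\le k\le2\Delta$. Set
$$
h=\lfloor\Delta/20\rfloor,\qquad f=\lceil0.98\Delta\rceil,\qquad j=\lceil\sqrt\Delta\,\rceil,\qquad\theta=\Delta^{-1/4},\qquad R=2.
$$

Each vertex has $\Delta$ slots, with one slot for each incident edge and the rest empty. A vertex is \emph{open} until Alice has made $h$ attempts there, and \emph{closed} afterward. An \emph{attempt} at an open vertex $x$ selects a uniformly random slot of $x$ and a uniformly random color. If the slot holds an uncolored edge $xy$, the vertex $y$ is open, and the color is legal, then Alice makes this move. Otherwise the attempt colors nothing.

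Let $C(x)$ be the set of colors at $x$. We call $x$ \emph{full} if $|C(x)|\ge f$. An uncolored edge $uv$ is \emph{dangerous} if both endpoints are full and closed, and $|C(u)\cap C(v)|<0.01\Delta$.

\begin{algorithm}[H]
\caption{Alice's turn, which ends as soon as she colors an edge}
\begin{algorithmic}[1]
\If{Bob has just colored an edge}
\State Flip a fair coin to choose one of its endpoints $x$. We say that Alice \emph{visits} $x$.
\State If $x$ is open, make an attempt at $x$. Otherwise, color a dangerous edge at $x$ if one exists.
\EndIf
\While{some vertex is open}
\State Make an attempt at an arbitrary open vertex.
\EndWhile
\State Color a dangerous edge if one exists, and otherwise any uncolored edge.
\end{algorithmic}
\end{algorithm}

An uncolored edge is \emph{blocked} if it has no legal color. We follow the game until the first edge is blocked, so all these moves are possible.

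\subsection{The potential function}

We use three types of summands.

\begin{enumerate}
\item[(S1)] Let $b(x)$ count the coin flips made for edges at $x$, and let $s(x)$ count the visits to $x$. The summand at $x$ is
$$
2\cosh\bigl(\theta(2s(x)-b(x))\bigr)\,(\cosh\theta)^{\Delta-b(x)}\,e^{-\sqrt\Delta}.
$$
\item[(S2)] Let $g(x)$ count the attempts at neighbors of $x$ that selected the edge to $x$. Let $n(x)\le h\Delta$ be the total number of attempts remaining at these neighbors. The summand at $x$ is
$$
e^{\theta(g(x)-h)}\Bigl(1+\frac{e^\theta-1}{\Delta}\Bigr)^{n(x)}e^{-\sqrt\Delta}.
$$
\item[(S3)] Let $J$ be a set of $j$ neighbors of $x$, and let $X$ be a set of $f$ colors. An attempt is a \emph{hit} if it colors an edge meeting $J$ with a color in $X$. Let $N$ count the hits so far. Let $\Lambda$ be the sum, over past attempts, of the fraction of their $k\Delta$ outcomes that were hits. For each $J$ and $X$, there is a summand at $x$ equal to
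$$
\exp\bigl(0.095\Lambda-0.1N-10^{-5}j\Delta\bigr).
$$
\end{enumerate}

Let $\Phi_x$ be the sum of the summands at $x$. Summand (S1) makes Alice answer about half of Bob's edges at each vertex. A closely related guarantee for the Maker--Breaker degree game was recently obtained by Chen, Chen \& Yang \cite{ccy}.

\begin{proposition}\label{game-safe}
Alice can select the outcomes of her coin flips and attempts so that $\Phi$ is always safe.
\end{proposition}
\begin{proof}
We have $\cosh\theta\le e^{\theta^2/2}$ and $e^\theta-1\le\theta+\theta^2$. So initially
$$
\Phi_x\le3e^{-\sqrt\Delta/2}+2^{2\Delta}\Delta^je^{-10^{-5}j\Delta}\le\tfrac14\Delta^{-5},
$$
and (P1) applies. The summands change only at coin flips and attempts, and each such step affects $\Phi$ only within a ball of radius $2$.

Summands (S1) and (S2) keep their expected values at every step. If an attempt hits with probability $p$, then (S3) is multiplied in expectation by $e^{0.095p}(1-p(1-e^{-0.1}))$. This is at most $1$, since $1-e^{-0.1}>0.095$. So (P3) applies at every step.
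\end{proof}

From now on Alice plays in this way. By (P2), every summand stays below $1$. In particular,
\begin{equation}\label{counts}
|2s(x)-b(x)|<\Delta^{3/4}\qquad\text{and}\qquad g(x)<h+\Delta^{3/4}.
\end{equation}

\begin{proposition}\label{open-prop}
While $x$ is open, and at the moment it closes, we have $|C(x)|\le0.21\Delta$. In particular, full vertices are closed.
\end{proposition}
\begin{proof}
Each visit to an open vertex produces an attempt, so $s(x)\le h$. By (\ref{counts}), Bob has colored at most $2h+\Delta^{3/4}+1$ edges at $x$. Alice has colored edges at $x$ only through attempts, and there are at most $h+g(x)$ such edges. The total is at most $4h+2\Delta^{3/4}+1\le0.21\Delta$.
\end{proof}

\begin{proposition}\label{danger-prop}
Fewer than $j$ edges at any vertex ever become dangerous.
\end{proposition}
\begin{proof}
Suppose that the edges $vu$ for $u\in J$ have all been dangerous, where $|J|=j$. Let $X$ be the first $f$ colors used at $v$, and consider summand (S3) for $v,J,X$.

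Attempts color edges at $u\in J$ only while $u$ is open. When $vu$ was dangerous, $u$ was already closed and $|C(u)\cap X|<0.01\Delta$. Hence $N\le0.01j\Delta$.

Each $u\in J$ has degree at least $f$. By Proposition~\ref{open-prop}, at the moment $u$ closed it had at least $0.77\Delta-j$ uncolored edges $uw$ with $w\notin J$. Fix one of them, and consider whichever of $u,w$ closed first. Before each of the $h$ attempts at that vertex, the edge was uncolored and both endpoints were open. So at least $f-0.42\Delta\ge0.56\Delta$ colors of $X$ were legal for it. The edge therefore contributed at least $0.56\Delta/(k\Delta)\ge0.28/\Delta$ to $\Lambda$ in each of these attempts.

Distinct edges correspond to disjoint outcomes, so
$$
\Lambda\ge j(0.77\Delta-j)\,h\cdot\frac{0.28}{\Delta}\ge0.0107j\Delta.
$$
Since $0.095\cdot0.0107-0.001>10^{-5}$, the summand exceeds $1$. This is a contradiction.
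\end{proof}

\subsection{Finishing the game}

\begin{proof}[Proof of Theorem~\ref{game-thm}]
Suppose an edge $uv$ becomes blocked. Then $|C(u)\cup C(v)|=k$, while each of the two sets has at most $\Delta-1$ colors. So each has at least $0.99\Delta+1$ colors, and they share fewer than $0.01\Delta$.

Say that $v$ became full after $u$. The edge $uv$ has been dangerous ever since, and during this period at least $0.01\Delta$ further edges at $v$ were colored. Those colored by Alice were dangerous, because $v$ was closed and a dangerous edge existed. By Proposition~\ref{danger-prop}, Bob colored at least $0.01\Delta-j$ of them.

All of Bob's moves, except possibly the last, were followed by a coin flip. By (\ref{counts}), the number of visits to $v$ during this period is at least
$$
\tfrac12(0.01\Delta-j-1)-\Delta^{3/4}>j.
$$
Each visit colored a different dangerous edge at $v$, contradicting Proposition~\ref{danger-prop}. So no edge is ever blocked, and Alice wins.

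This holds for $\Delta\ge\Delta_0$, where $\Delta_0\ge200$ is a constant. For smaller $\Delta$, we have $\chi'_g\le2\Delta-1$. Hence $c=1/\Delta_0$ works for every graph.
\end{proof}

\section{Hypergraphs of bounded rank}\label{hyper-sec}

Proposition~\ref{swap-prop} uses the fact that two matchings differ on paths and cycles. In a hypergraph they can differ on an expander, which cannot be cut cheaply. We exploit this to prove Theorem~\ref{hyper-thm}.

The construction has two kinds of edges. \emph{Heavy} edges force almost every color to make one global choice from a set $[N]$. This choice nearly determines which \emph{light} edges can receive the color, much as a vertex set determines an induced matching in a Ruzsa--Szemer\'edi graph \cite{rs}. A fractional coloring can average over all the choices. A coloring with about the same number of colors must miss a constant fraction of the light edges.

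\subsection{Forcing a global choice}

Fix a sufficiently small $\eta>0$. Implied constants in this section are absolute. Let $q$ be a large integer, let $N=8q$, and let $\mathcal B$ be the set of maps $\pi:[N]\to[q]$ whose fibers all have size $8$. Give $\Omega=\mathbb Z_3^N\times\mathcal B$ the uniform measure, and let $n=|\Omega|$.

A \emph{random pair} consists of $(x,\pi)$ and $(x+s,\pi')$, where $x\in\mathbb Z_3^N$, $s\in\{1,2\}^N$ and $\pi,\pi'\in\mathcal B$ are independent and uniform. For $I\subseteq\Omega$, let $\rho(I)$ be the probability that both points lie in $I$.

\begin{proposition}\label{sparse-prop}
There is a graph $K$ on $\Omega$, of maximum degree at most $24/\eta^2$, such that adjacent points differ in every coordinate $x_i$, and every independent set $I$ has $\rho(I)\le\eta$.
\end{proposition}
\begin{proof}
Sample $\lceil2n/\eta\rceil\le3n/\eta$ independent random pairs. A fixed set with $\rho\ge\eta/2$ contains none of them with probability at most $e^{-n}<2^{-n}$. So for some sample, every such set contains a pair.

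Let $B$ be the set of points in more than $24/\eta^2$ of these pairs, so that $|B|\le\eta n/4$. Let $K$ consist of the pairs that avoid $B$. If $I$ is independent in $K$, then $I\setminus B$ contains no sampled pair. Thus $\rho(I)\le\rho(I\setminus B)+2|B|/n\le\eta$.
\end{proof}

The next result is a robust form of the stability theorem of Alon, Dinur, Friedgut \& Sudakov \cite{adfs}. Its second half is a Friedgut--Kalai--Naor argument \cite{fkn}, carried out by splitting the coordinates in two (compare \cite{jow}).

\begin{proposition}\label{dict-prop}
Let $I\subseteq\Omega$ have density $\mu$, with $\rho(I)\le\eta$. Then $\mu\le\frac13+2\eta$. If also $\mu\ge\frac13-\sqrt\eta$, then for some $i\in[N]$ and $a\in\mathbb Z_3$, all but $O(\sqrt\eta\,n)$ of the points with $x_i=a$ lie in $I$.
\end{proposition}
\begin{proof}
Let $f=1_I$. Write the orthogonal decomposition $f=\mu+\sum_ig_i+f^*$, where $g_i=\bE[f\mid x_i]-\mu$. Put $w_i=\|g_i\|_2^2$, $W=\sum_iw_i$ and $\delta=\|f^*\|_2^2$. Then $W+\delta=\mu-\mu^2$.

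Consider the averaging operator of the random pair. A character of $\mathbb Z_3^N$ involving $t$ coordinates has eigenvalue $(-1/2)^t$. A function with mean zero over $\pi$ for every $x$ has eigenvalue $0$. Hence
$$
\eta\ge\rho(I)\ge\mu^2-\tfrac12W-\tfrac18\delta=\tfrac12\mu(3\mu-1)+\tfrac38\delta.
$$
This gives $\mu\le\frac13+2\eta$. If $\mu\ge\frac13-\sqrt\eta$, it also gives $\delta=O(\sqrt\eta)$ and $W\ge\frac15$.

Fix $S\subseteq[N]$. Let $Y=(x_i)_{i\in S}$, and let $Y'$ consist of $\pi$ and the other coordinates. Put
$$
A=\bE[f\mid Y]-\mu,\qquad B=\bE[f\mid Y']-\mu,\qquad h=\mu+A+B.
$$
Let $\Pi$ be the orthogonal projection whose kernel is spanned by the functions of $Y$ and the functions of $Y'$. Then $\Pi f=f-h$ has norm at most $\sqrt\delta$, and $\Pi(h^2)=2AB$. Since $f^2=f$, we have
$$
2AB=\Pi f-\Pi\bigl((f-h)(f+h)\bigr).
$$
Now $|f+h|\le3$ pointwise, and $A,B$ are independent. So $2\|A\|_2\|B\|_2\le4\sqrt\delta$, and therefore
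\begin{equation}\label{split}
w(S)\,(W-w(S))\le\|A\|_2^2\|B\|_2^2\le4\delta.
\end{equation}

If every $w_i$ were at most $W/2$, some $S$ would have $W/4\le w(S)\le3W/4$, contradicting (\ref{split}). So some $w_i$ exceeds $W/2$. Taking $S=\{i\}$ gives $W-w_i\le40\delta$, and hence $\|f-\bE[f\mid x_i]\|_2^2\le41\delta$.

Rounding $\bE[f\mid x_i]$ to the nearest integer gives a Boolean function of $x_i$ that differs from $f$ on at most $164\delta n$ points. Its mean is a multiple of $\frac13$ and is within $O(\sqrt\eta)$ of $\frac13$. So it is the indicator of $x_i=a$ for some $a$.
\end{proof}

\subsection{The construction}

The vertices of our hypergraph $\mathcal H$ are the edges of $K$, together with three \emph{ports} for each point of $\Omega$. Let $\mathbf1$ be the all-ones vector.
\begin{enumerate}
\item For each $\omega\in\Omega$, there are $q$ copies of a \emph{heavy} edge. It consists of the edges of $K$ at $\omega$ and the three ports of $\omega$.
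\item For each $(x,\pi)\in\Omega$ and $j\in[q]$, there is one \emph{light} edge $e(x,\pi,j)$. It consists of the first port of $(x,\pi)$, the second port of $(x+\mathbf1,\pi)$, and the third port of $(x+2\cdot\mathbf1+1_{\pi^{-1}(j)},\pi)$.
\end{enumerate}
Every edge has at most $24/\eta^2+3$ vertices.

\begin{proposition}\label{frac-prop}
We have $q\le\chi'_f(\mathcal H)\le3q$.
\end{proposition}
\begin{proof}
The lower bound comes from the parallel edges. For the upper bound, choose $i\in[N]$ and $a\in\mathbb Z_3$ uniformly. Take one uniformly random copy of the heavy edge at each point with $x_i=a$. Also take every light edge $e(x,\pi,j)$ with $\pi(i)=j$ and $x_i=a+1$. Each edge is taken with probability $\frac1{3q}$.

The chosen heavy edges are disjoint, because points adjacent in $K$ differ in coordinate $i$. The three points of a chosen light edge have $i$-th coordinates $a+1$, $a+2$ and $a+1$, so it avoids the chosen heavy edges. Finally, any port of a chosen light edge determines $\pi$, hence $j=\pi(i)$, and hence $x$. So the chosen light edges are disjoint, and we have a matching.
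\end{proof}

\begin{proposition}\label{int-prop}
We have $\chi'(\mathcal H)>3(1+\eta)q$.
\end{proposition}
\begin{proof}
Suppose there is a proper coloring with $Q\le3(1+\eta)q\le4q$ colors. Let $I_c$ be the set of points that have a heavy edge of color $c$, and let $\mu_c$ be its density. Each $I_c$ is independent in $K$, so $\mu_c\le\frac13+2\eta$. The average of the $\mu_c$ is $q/Q\ge\frac13-\eta$.

Call $c$ \emph{typical} if $\mu_c\ge\frac13-\sqrt\eta$. By Markov's inequality, at most $3\sqrt\eta\,Q$ colors are not typical. Each color has at most $n$ light edges, since there are $n$ first ports. So these colors account for $O(\sqrt\eta\,qn)$ light edges.

For a typical color $c$, take $i_c$ and $a_c$ from Proposition~\ref{dict-prop}. Suppose $e(x,\pi,j)$ has color $c$ and $\pi(i_c)\ne j$. Its three points take all three values in coordinate $i_c$, so one of them takes the value $a_c$. That point is not in $I_c$, because its heavy edges meet $e(x,\pi,j)$. There are $O(\sqrt\eta\,n)$ such points, each with three ports. So color $c$ has $O(\sqrt\eta\,n)$ light edges of this kind.

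Let $S=\{i_c:c\text{ typical}\}$. We have shown that only $O(\sqrt\eta\,qn)$ light edges $e(x,\pi,j)$ have $j\notin\pi(S)$. But $|S|\le4q$, so for fixed $j$ and uniformly random $\pi$,
$$
\Pr\bigl(j\notin\pi(S)\bigr)=\prod_{t=0}^{|S|-1}\Bigl(1-\frac8{8q-t}\Bigr)\ge\Bigl(1-\frac2q\Bigr)^{4q}\ge e^{-9}.
$$
Hence at least $e^{-9}qn$ light edges have $j\notin\pi(S)$. This is a contradiction when $\eta$ is a sufficiently small absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyper-thm}]
Pad each edge of $\mathcal H$ with its own new vertices, up to size $r=\lfloor24/\eta^2\rfloor+4$. The result is $r$-uniform, has no repeated edges, and has the same matchings. Now apply Propositions~\ref{frac-prop} and \ref{int-prop}, and let $q\to\infty$.
\end{proof}

\section{Conclusion}

Our strategies are explicit, but we do not know how to run them in polynomial time, because each use of (P3) evaluates Shearer's polynomial. We have also not optimized the exponent $3/4$ or the constant $1.99$. In particular, we do not know whether $\chi'_P=\chi'$ for every multigraph, and the best asymptotic constant for $\chi'_g$ lies somewhere between $1.008$ and $1.99$.

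The rank in Theorem~\ref{hyper-thm} is a large constant. We do not know whether Kahn's conjecture already fails in rank $3$.

\end{document}
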